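\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\def\D{\mathbf{D}^\mathrm{b}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\Q{\mathcal{Q}}
\def\X{\mathcal{X}}
\def\P{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\fa{\mathfrak{a}}
\def\knr{k^{\mathrm{nr}}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{Birational classification of quadric surface bundles with large discriminant}
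\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Q\to S$ be a quadric surface bundle with smooth total space and discriminant $\Delta$, over a smooth complex projective variety of any dimension. Suppose that it has no rational section. We prove that $\Q$ is irrational if $14K_S+\Delta$ is pseudo-effective. If this divisor is big, we find all Mori fiber spaces birational to $\Q$ and show that the even Clifford algebra is a complete birational invariant. No generality assumption is made. Over a rational surface, in the latter range, it follows that a quadric surface bundle is rational exactly when its residual category is the derived category of a smooth projective variety. Over $\P^2$, the irrational bundles in this range are classified up to birational equivalence by their residual categories.
\end{abstract}

\maketitle

\tableofcontents

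\section{Introduction}
The derived category of a flat quadric surface bundle $p\colon \Q\to S$ decomposes as
\begin{equation*}
    \D(\Q)=\langle \A_{\Q},\ p^*\D(S),\ p^*\D(S)\otimes\O_{\Q/S}(1)\rangle ,
\end{equation*}
and the \textit{residual category} $\A_{\Q}$ is the derived category of modules over the even Clifford algebra \cite{Kuz08}. When $\Q$ is smooth and $S$ is a smooth surface, Xie \cite{Xie} identified $\A_{\Q}$ with the twisted derived category of a surface, and showed that the twist vanishes exactly when $p$ has a rational section. Cheng and Olander \cite{CO} have since extended the twisted description to many other quadric bundles. Much of the interest in these results comes from the expectation that $\A_{\Q}$ governs the birational geometry of $\Q$; see \cite{Kuz10, ABB}. One implication is elementary: if $S$ is rational and $p$ has a rational section, then $\Q$ is rational. In this paper we prove the converse, and solve the birational classification problem, for all smooth quadric surface bundles whose discriminant is large.

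Let $\Delta\subset S$ be the discriminant divisor, let $k=\CC(S)$, and let $Q$ be the generic fiber of $p$. By a \textit{Fano fibration} we mean a contraction $\tau\colon X\to Y$ of normal projective varieties with $\dim Y<\dim X$, such that $X$ has canonical singularities and $-K_X$ is $\tau$-ample. In the first two statements, $S$ has arbitrary dimension.
{\renewcommand{\thetheorem}{\ref{main1}}
\begin{theorem}
Let $p\colon\Q\to S$ be a quadric surface bundle without a rational section.

(1) If $14K_S+\Delta$ is pseudo-effective, then $\Q$ is not rational.

(2) If $14K_S+\Delta$ is big, then for every Fano fibration $\tau\colon X\to Y$ and every birational map $\chi\colon X\dashrightarrow\Q$, the map $p\circ\chi$ factors rationally through $\tau$. If $\tau$ is a Mori fiber space, then it is birational over $S$ either to $Q\to\Spec k$ or to the conic bundle $\Bl_BQ\to\P^1_k$ for a closed point $B\in Q$ of degree $2$.
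\end{theorem}
}
Thus, if $S$ is rational and $14K_S+\Delta$ is pseudo-effective, then $\Q$ is rational if and only if $p$ has a rational section. Part (2) gives the classification.
{\renewcommand{\thetheorem}{\ref{torelli}}
\begin{cor}
In the hypotheses of Theorem \ref{main1} (2), a quadric surface bundle $\Q'\to S'$ is birational to $\Q$ if and only if there is an isomorphism $\CC(S)\cong\CC(S')$ under which the even Clifford algebras of the generic fibers are isomorphic.
\end{cor}
}
Over surfaces, these results can be expressed through the residual category alone.
{\renewcommand{\thetheorem}{\ref{main2}}
\begin{theorem}
Let $S$ be a rational surface and assume that $14K_S+\Delta$ is big. Then the following are equivalent: (a) $\Q$ is rational; (b) $p$ has a rational section; (c) $\A_{\Q}\cong\D(Z)$ for a smooth projective variety $Z$; (d) some Hodge class in $H^4(\Q,\ZZ)$ has odd degree on the fibers of $p$.
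\end{theorem}
}
{\renewcommand{\thetheorem}{\ref{main3}}
\begin{theorem}
Let $\Q$ and $\Q'$ be quadric surface bundles over $\P^2$. Assume that $\Q$ is irrational and that its discriminant has degree greater than $42$. Then $\Q$ and $\Q'$ are birational if and only if $\A_{\Q}\cong\A_{\Q'}$.
\end{theorem}
}

Theorem \ref{main1} is the counterpart of Sarkisov's theorem on conic bundles \cite{Sar80, Sar82}, where the relevant divisor is $4K_S+\Delta$. For conic bundle threefolds, the sharp irrationality bound $2K_S+\Delta$ was recently obtained in \cite{CKPZ}. Rigidity theorems for fibrations of higher relative dimension, such as those of Pukhlikov \cite{Puk98, Puk15}, concern birationally rigid fibers and impose conditions on the singular fibers. An anisotropic quadric surface is not birationally rigid. Moreover, at a general point of $\Delta$ the fiber of $p$ is irreducible, and $p$ has sections \'etale locally there.

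For quadric surface bundles over $\P^2$, Hassett, Pirutka and Tschinkel \cite{HPT} and Schreieder \cite{Sch} proved that the very general member of most families is not stably rational, while the members with a rational section are dense \cite{HPT, Pau}. This leaves the other special members undecided. Theorem \ref{main2} decides all of them when $\Delta$ is large. The situation differs from that of cubic fourfolds: there the very general member is irrational \cite{KKPY}, but irrational cubics with geometric residual category have been announced in \cite{OAI}.

We do not expect the constant $14$ to be optimal. It cannot be replaced by $2$ in Theorem \ref{main1} (1), nor by a number less than $4$ in part (2); see Example \ref{sharp}. Our results do not reach bundles with small discriminant, and they say nothing about stable rationality.

All the statements above are deduced from one inequality, which takes the place of the Noether--Fano analysis of maximal singularities.
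{\renewcommand{\thetheorem}{\ref{positivity}}
\begin{theorem}
Assume that $p$ has no rational section. Let $\pi\colon W\to S$ be a smooth projective variety birational to $\Q$ over $S$, and let $H$ be a nef $\QQ$-divisor on $W$ such that $K_W+H$ is pseudo-effective on the generic fiber of $\pi$. Then $K_W+H-\pi^*(K_S+\frac1{14}\Delta)$ is pseudo-effective.
\end{theorem}
}
Without the term $\frac1{14}\Delta$, this is a form of weak positivity and holds for every fibration. To gain that term, we run the minimal model program for $K_W+H$ on the generic fiber. By the work of Iskovskikh \cite{Isk96} and Trepalin \cite{Tre}, it ends either with $Q$ (Case 1) or with a conic bundle of degree $6$ (Case 2). In both cases we write down relative pluricanonical forms that vanish over $\Delta$ on \textit{every} birational model.

In Case 1, such a form is attached to each basis of a plurianticanonical system of $Q$. Its polar divisor is of basis type in the sense of Fujita and Odaka \cite{FO}. The use of these divisors to prove positivity in families comes from \cite{CP, XZ}; the additional point here is the vanishing along $\Delta$, proved in Proposition \ref{quadricform}. In Case 2, we combine a version of Sarkisov's discriminant inequality with the canonical bundle formula, and then descend to $S$ using logarithmic forms on $\P^1$, in the spirit of \cite{Kaw97}. Section \ref{prelim} contains the facts about $Q$ that we need, Section \ref{forms} constructs the forms, and Section \ref{possec} proves Theorem \ref{positivity}. The classification is in Section \ref{classsec} and examples are in Section \ref{exsec}.

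\medskip
\noindent{\bf Convention.}
We work over $\CC$. A \textit{quadric surface bundle} is a smooth divisor $\Q\subset\P_S(\E)$ of relative degree $2$, where $\E$ is a vector bundle of rank $4$ on a smooth projective variety $S$. Flatness is not required; it is automatic when $S$ is a surface. We always assume $\Delta\neq0$. Equivalences of categories are exact and $\CC$-linear.

\section{Discriminants and minimal models}\label{prelim}

\subsection{The discriminant}
Let $q$ be a quadratic form defining $Q$ and let $\delta=\det q\in k^*/k^{*2}$. The two rulings of $Q$ are defined over $k(\sqrt\delta)$. A prime divisor on a model of $k$ is a \textit{branch divisor} if $\delta$ has odd order along it.

\begin{lemma}\label{disclem}
The divisor $\Delta$ is reduced, so its components are branch divisors. The pair $(S,\frac1{14}\Delta)$ is canonical.
\end{lemma}
\begin{proof}
Near a point $s$ of corank $c$, split the form as $q'\perp q''$, where $q'$ is non-degenerate and $q''$ has $c$ variables and vanishes at $s$. The first derivatives of $q''$ along $S$ span a linear system of quadrics on $\P^{c-1}$. It has no base point because $\Q$ is smooth; in particular $c\leqslant\dim S$. By Bertini's theorem a general member is non-degenerate, so $\Delta$ has multiplicity exactly $c\leqslant4$ at $s$. At a general point of a component of $\Delta$ the system consists of one quadric, which forces $c=1$. Finally, a $\QQ$-divisor of multiplicity at most $1$ on a smooth variety gives a canonical pair \cite[3.14.1]{Kol}.
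\end{proof}

Since $\Delta\neq 0$, the element $\delta$ is not a square and $Q$ has Picard rank one.

\subsection{Minimal models of an anisotropic quadric}
In this subsection $Q(k)=\emptyset$. By Springer's theorem and the Lang--Nishimura lemma, every closed point of a smooth projective $k$-surface birational to $Q$ has even degree. We will use Wadsworth's theorem \cite{Wad}: anisotropic quadric surfaces that are birational over $k$ are isomorphic. The next statement is contained in \cite[\S4]{Tre}; we recall how it follows from Iskovskikh's classification.

\begin{prop}\label{models}
Let $F$ be a two-dimensional Mori fiber space over $k$ that is birational to $Q$. Then either $F\cong Q$, or $F\cong\Bl_BQ$ for a closed point $B$ of degree $2$, with the conic bundle $F\to\P^1_k$ cut out by the planes through $B$.
\end{prop}
\begin{proof}
A birational map $Q\dashrightarrow F$ is a composition of links, listed in \cite[Theorems 2.5 and 2.6]{Isk96}. From a del Pezzo surface of degree $8$ and rank one, a link centered at a point of even degree leads to another such surface (points of degree $4$ or $6$) or to a conic bundle with $K^2=6$ (points of degree $2$). From a conic bundle with $K^2=6$, a link leads to another such conic bundle or back to degree $8$. So $F$ is of one of these two kinds.

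In the first case $F$ is a form of $\P^1\times\P^1$. The map $\Br(k)\to\Br(k(F))=\Br(k(Q))$ is injective because $Q$ has Picard rank one and its hyperplane class is defined over $k$. Hence the class $(1,1)$ on $F$ is defined over $k$. So $F$ is a quadric, and $F\cong Q$ by Wadsworth's theorem. In the second case $F$ is not a minimal surface \cite[Theorem 4]{Isk79}, so it is the blow-up of a closed point on a del Pezzo surface of rank one. The point has even degree at most $3$. Thus it has degree $2$, and the del Pezzo surface is $Q$ by the first case. The other extremal ray of $\Bl_BQ$ is given by the planes through $B$.
\end{proof}

\begin{lemma}\label{lctlem}
Let $\fa$ be the base ideal of a linear subsystem of $|-mK_Q|$ that is defined over $k$ and has no fixed curve. If $\fa$ has order at most $m$ at every geometric point, then $(Q,\fa^{5/(4m)})$ is log canonical.
\end{lemma}
\begin{proof}
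Let $x$ be a geometric base point. Two general members meet in a scheme of length $8m^2$, and the Galois orbit of $x$ has at least two elements. So the Samuel multiplicity of $\fa_x$ is at most $4m^2$. By \cite[Theorem 1]{Kwk}, the log canonical threshold $c$ of $\fa_x$ is computed by a weighted blow-up, say with weights $\alpha\geqslant\beta$. If $h$ is the weighted order of $\fa_x$, then $c=(\alpha+\beta)/h$. The bound on the order gives $h\leqslant\alpha m$, and the bound on the multiplicity gives $h^2/(\alpha\beta)\leqslant4m^2$. With $r=\beta/\alpha\leqslant 1$, we get
\begin{equation*}
    cm\geqslant\max\Big\{1+r,\ \frac{1+r}{2\sqrt r}\Big\}.
\end{equation*}
The first term is at least $\frac54$ for $r\geqslant\frac14$, and the second is at least $\frac54$ for $r\leqslant\frac14$.
\end{proof}

\section{Relative pluricanonical forms}\label{forms}
In this section $\pi\colon W\to S$ is any surjective morphism of smooth projective varieties with geometrically integral generic fiber $W_k$, where $k=\CC(S)$. We fix a prime divisor $E\subset W$ whose image $P\subset S$ is a prime divisor. Let $t$ be a local equation of $P$ and let $b=\ord_Et$.

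\subsection{Orders along vertical divisors}
A rational section $\theta$ of $\omega_{W_k}^r$, $r\in\ZZ$, is a rational section of $\omega_{W/S}^r$. Define $w(\theta)\in\frac1b\ZZ$ by
\begin{equation}\label{wdef}
    \ord_E\theta=b\,w(\theta)+r(b-1).
\end{equation}
If $\eta$ generates $\omega_S(P)$ at the generic point of $P$, then $b\,w(\theta)$ is the order of $\theta\otimes\pi^*\eta^r$ as a section of $\omega_W(E)^r$. This description gives the following properties.
\begin{itemize}
    \item The function $w$ is additive on products. For $r=0$ it is the valuation of $E$, normalized by $w(t)=1$, and it depends only on this valuation for every $r$.
    \item We have $w(\dlog f_1\wedge\dots\wedge\dlog f_d)\geqslant0$ for $d=\dim W_k$, because a wedge product of logarithmic forms is logarithmic.
    \item The number $w(\theta)$ does not change if $k$ is replaced by a finite extension and the valuation by any of its extensions, because ramification is tame.
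\end{itemize}
So we may extend $w$ over algebraic extensions of $k$. Let $\knr$ be the fraction field of the strict henselization of $\O_{S,P}$, and let $\kappa$ be its algebraically closed residue field. The finite extensions of $\knr$ are the fields $\knr(t^{1/e})$, and every conic over them has a point.

We call $x$ a \textit{Gauss coordinate} over a field $k'$ if $w(\sum c_ix^i)=\min w(c_i)$ for all $c_i\in k'$. Equivalently, $w(x)=0$ and the residue of $x$ is transcendental over the residue field of $k'$.

\begin{lemma}\label{gauss}
Let $k'=\knr(t^{1/e})$ with $b\mid e$, and extend $w$ to $k'(W_k)$. If $x\in k'(W_k)$ is transcendental over $k'$, then $(x-c_0)/c_1$ is a Gauss coordinate for some $c_0,c_1\in k'$.
\end{lemma}
\begin{proof}
The fields $k'$ and $k'(W_k)$ have the same value group. The residue field of $k'(W_k)$ has transcendence degree $\dim W_k$ over $\kappa$. By Abhyankar's inequality, that of $k'(x)$ has transcendence degree one. Hence the values $w(x-c)$, $c\in k'$, are bounded above: otherwise every rational function of $x$ would be approximated by constants. Choose $c_0$ with $w(x-c_0)$ maximal and $c_1$ of the same value. By maximality, the residue of $(x-c_0)/c_1$ is not in $\kappa$.
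\end{proof}

\subsection{Forms attached to bases}
Let $Q$ be a smooth quadric surface over $k$. Choose coordinates $x,y$ on $Q_{\bar k}\cong\P^1\times\P^1$ and put $\Omega=\dlog x\wedge\dlog y$. The sections $x^iy^j\Omega^{-m}$ with $|i|,|j|\leqslant m$ form a basis of $H^0(Q_{\bar k},\omega^{-m})$, which has dimension $N=(2m+1)^2$. Up to sign, their wedge product does not depend on the coordinates, because every character of $(\PGL_2\times\PGL_2)\rtimes\ZZ/2$ has order at most $2$. For a basis $s=(s_1,\dots,s_N)$ of $H^0(Q,\omega^{-m})$, let $d(s)$ be the square of its determinant with respect to the monomial basis. This element is Galois invariant, so $d(s)\in k^*$. Put
\begin{equation}\label{thetas}
    \theta_s=\frac{d(s)}{(s_1\cdots s_N)^2}.
\end{equation}
This is a rational section of $\omega_Q^{2mN}$, and it does not change when the $s_i$ are rescaled.

\begin{prop}\label{quadricform}
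Assume that $W_k$ is birational to $Q$. Then $\ord_E\theta_s\geqslant0$. If $P$ is a branch divisor, then $\frac1{2mN}\ord_E\theta_s\geqslant\frac b6$.
\end{prop}
\begin{proof}
If $b\geqslant2$, then $b-1\geqslant\frac b2$. So by (\ref{wdef}) it suffices to prove $w(\theta_s)\geqslant0$ in general, and $w(\theta_s)\geqslant\frac{2mN}6$ when $b=1$ and $P$ is a branch divisor.

Let $k'=\knr(t^{1/2b})$, with valuation ring $R$. Then $Q_{k'}\cong\P^1\times\P^1$, and by Lemma \ref{gauss} we may take Gauss coordinates $x,y$ on the two factors. Put $A=w(\Omega)\geqslant0$. We claim that, for any such coordinates,
\begin{equation}\label{third}
    w(\theta_s)\geqslant 2mN\cdot\frac A3 .
\end{equation}
Write $s_i=f_i\Omega^{-m}$ and rescale so that $w(f_i)=0$. By the elementary divisor theorem, the lattice $\bigoplus Rx^iy^j$ has a basis $e_1,\dots,e_N$ such that $c_1e_1,\dots,c_Ne_N$ is a basis of $\bigoplus Rf_i$ for some $c_i\in k'$. Then $w(c_ie_i)\geqslant0$, and so
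\begin{equation*}
    w(\theta_s)=2\sum w(c_i)+2mNA\geqslant 2mNA-2w(e_1\cdots e_N).
\end{equation*}
Thus (\ref{third}) follows from $w(e_1\cdots e_N)\leqslant\frac23mNA$, which we now prove.

Consider the model $\X=\P^1_R\times_R\P^1_R$ given by $x,y$, with closed fiber $\X_0$. The center of $w$ on $\X$ dominates both factors of $\X_0$. If it is $\X_0$, then $w(e_i)=0$ for all $i$ and we are done. Otherwise it is a curve $Z$ whose two degrees are positive. The reductions of the $e_i$ form a basis of $H^0(\X_0,\O(2m,2m))$. At most $(2m+1-j)^2$ of them vanish to order $\geqslant j$ along $Z$ for $1\leqslant j\leqslant 2m$, and none vanishes to higher order. So the reduction of $e_1\cdots e_N$ vanishes along $Z$ to order at most
\begin{equation*}
    \sum_{l=1}^{2m}l^2=\frac{m(2m+1)(4m+1)}3\leqslant\frac23mN.
\end{equation*}
By inversion of adjunction \cite[Theorem 7.5]{Kol}, the pair $(\X,\X_0+\frac3{2mN}\dv(e_1\cdots e_N))$ is log canonical at the generic point of $Z$. (All these data descend to a finite extension of $k$.) At that point $\Omega$ generates $\omega_{\X/R}$, so $A$ is the log discrepancy of $w$ with respect to $(\X,\X_0)$. Therefore $w(e_1\cdots e_N)\leqslant\frac23mNA$, as required.

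Now let $b=1$ and let $P$ be a branch divisor. The involution $\iota$ of $k'=\knr(\sqrt t)$ exchanges the two rulings. It preserves $w$, since $k'(Q)/\knr(Q)$ is totally ramified at $w$. So we may choose $y=\iota(x)$. Then $\iota(\Omega)=-\Omega$, and $\Omega/\sqrt t$ is defined over $\knr$. Since $b=1$, we get $w(\Omega/\sqrt t)\in\ZZ$. Thus $A\in\frac12+\ZZ$, so $A\geqslant\frac12$, and (\ref{third}) finishes the proof.
\end{proof}

The same construction applies to a smooth conic $C$ over $k$. Here $N=2m+1$, the monomial basis is $x^j(\dlog x)^{-m}$ with $|j|\leqslant m$, and $\theta_s$ is again defined by (\ref{thetas}).

\begin{prop}\label{conicform}
Assume that $W_k=C$. Then $\ord_E\theta_s\geqslant0$. If the Brauer class of $C$ is ramified along $P$, then $\frac1{2mN}\ord_E\theta_s\geqslant\frac b4$.
\end{prop}
\begin{proof}
Over $\knr(t^{1/b})$, choose a Gauss coordinate $x$ on $C$. Then $w(\dlog x)=0$. Write $s_i=\sum_jc_{ij}x^j(\dlog x)^{-m}$ and rescale so that $w(s_i)=0$. Then $w(c_{ij})\geqslant0$ and $w(\theta_s)=2w(\det(c_{ij}))\geqslant0$.

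As before, it remains to treat $b=1$ in the ramified case. The class of $C$ vanishes in $k(C)$, so its residue along $P$ becomes a square in $\CC(E)$. Hence $E$ is not geometrically irreducible over $P$, and the valuation of $E$ has two distinct extensions $w,w'$ to $\knr(C)$. Each has a Gauss coordinate. By the Cartan decomposition of $\PGL_2(\knr)$, we may take these to be $x$ and $x/t^n$ with $n\geqslant1$. Since $s_i$ is defined over $k$, we have $w(s_i)=w'(s_i)$, and we rescale so that both are zero. Then $w(c_{ij})\geqslant\max\{0,-jn\}$. It follows that $w(\theta_s)\geqslant2(1+\dots+m)=m(m+1)\geqslant\frac{2mN}4$.
\end{proof}

\subsection{Logarithmic forms on the line}
In this subsection $W_k=\P^1_k$.

\begin{lemma}\label{lineform}
Let $\Sigma$ be a $\QQ$-divisor of degree $2$ on $\P^1_k$ with coefficients in $[0,1]$. Then there are $r>0$ and a rational section $\theta_\Sigma$ of $\omega^r_{\P^1_k}$ with divisor $-r\Sigma$ such that $w(\theta_\Sigma)\geqslant0$ for every $E$.
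\end{lemma}
\begin{proof}
Over a finite Galois extension, $\Sigma$ is supported on rational points $z_i$. The vertices of the polytope of vectors with entries in $[0,1]$ and sum $2$ have two entries equal to $1$. So $\Sigma=\sum_{i<j}c_{ij}(z_i+z_j)$ with rational $c_{ij}\geqslant0$ and $\sum c_{ij}=1$. Let $u_{ij}$ be a function with divisor $z_i-z_j$. Clear denominators in $\prod(\dlog u_{ij})^{c_{ij}}$ and multiply its Galois conjugates together.
\end{proof}

Now let $Q$ be anisotropic with $\delta$ not a square, and let $B\in Q$ be a point of degree $2$. After scaling, we can write
\begin{equation*}
    q=x_1^2-ax_2^2+q_2(y_1,y_2),\qquad B=Q\cap\{y_1=y_2=0\}.
\end{equation*}
Then $\delta=a\delta_2$, where $\delta_2$ is the discriminant of $q_2$. The conic bundle $\Bl_BQ\to\P^1_k$ is given by $[y_1:y_2]$, and its generic fiber has Brauer class $\gamma=(a,-q_2(y,1))$, where $y=y_1/y_2$. The fibers are smooth away from the closed point $D=\{q_2=0\}$ of degree $2$. The residue of $\gamma$ at $D$ is the class of $a$ in $k(\sqrt{\delta_2})$. It is non-trivial because neither $a$ nor $a\delta_2$ is a square in $k$.

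Write $q_2=\ell_1\ell_2$ over $k(\sqrt{\delta_2})$ and put $u=\ell_1/\ell_2$. Conjugation changes the sign of $\dlog u$. So $\theta_D=(\dlog u)^2$ is defined over $k$. It has divisor $-2D$, and $w(\theta_D)\geqslant0$ for every $E$.

\begin{lemma}\label{dichotomy}
Assume that $b=1$ and that $P$ is a branch divisor. Then $w(\theta_D)\geqslant1$, or $\gamma$ is ramified along $E$.
\end{lemma}
\begin{proof}
If $\delta_2$ has odd order along $P$, then $w(\dlog u)\in\frac12+\ZZ$, because $\dlog u/\sqrt{\delta_2}$ is defined over $k$. So $w(\theta_D)\geqslant1$.

Otherwise $a$ has odd order along $P$, and $u$ is defined over $\knr$. Rescale $u$ so that $w(u)=0$, and let $\bar u$ be its residue. If $\bar u\in\kappa$, then $u=u_0+tu'$ with $u_0\in\knr$ and $w(u')\geqslant0$. In this case $\dlog u=t(u'/u)\dlog u'$ has $w\geqslant1$. If $\bar u\notin\kappa$, then $u$ is a Gauss coordinate and the residue field of $w$ is $\kappa(\bar u)$. Over $\knr$ we have $\gamma=(a,cu)$ for a constant $c$. The residue of this symbol is the class of $\bar u$, which is not a square.
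\end{proof}

\section{Positivity of adjoint divisors}\label{possec}

\begin{theorem}\label{positivity}
Let $p\colon\Q\to S$ be a quadric surface bundle without a rational section. Let $\pi\colon W\to S$ be a smooth projective variety birational to $\Q$ over $S$, and let $H$ be a nef $\QQ$-divisor on $W$ such that $K_W+H$ is pseudo-effective on $W_k$. Then $K_W+H-\pi^*(K_S+\frac1{14}\Delta)$ is pseudo-effective.
\end{theorem}

The proof occupies the whole section.

\subsection{Reductions}
The pseudo-effective cone is closed, so we may assume that $H$ is ample. Run the $K$-minimal model program of the surface $W_k$ with scaling of $H$. It ends at the pseudo-effective threshold, a rational number $c\in(0,1]$. It suffices to prove the theorem for $cH$, so we assume $c=1$. We obtain a birational morphism $\sigma\colon W_k\to F$ onto a Mori fiber space, with
\begin{equation}\label{mmp}
    K_{W_k}+H=\sigma^*(K_F+H_F)+G,\qquad H_F=\sigma_*H.
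\end{equation}
Here $G$ is effective and $\sigma$-exceptional, and $K_F+H_F$ is nef and trivial on the fibers of the Mori fibration. By Proposition \ref{models}, there are two cases.

\textit{Case 1}: $F\cong Q$ and $K_F+H_F\sim_{\QQ}0$.

\textit{Case 2}: $F\cong\Bl_BQ$ and $K_F+H_F\sim_{\QQ}ef$ with $e\geqslant0$, where $f$ is the class of a fiber of $F\to\P^1_k$. In particular $H_F\cdot f=2$.

We now change models. Denote the original varieties by $W_0$ and $S_0$. Choose smooth projective birational models $W\to W_0$ and $S\to S_0$ with a morphism $\pi\colon W\to S$. In Case 2, we require that $\pi$ factors as $W\xrightarrow{\varphi}T\xrightarrow{\psi}S$, where $T$ is smooth and projective, $T_k=\P^1_k$, and $\varphi$ induces the conic bundle. A prime divisor of $W$ is called \textit{negligible} if it is exceptional over $W_0$. We arrange the following.
\begin{itemize}
    \item[($*$)] The image of a non-negligible prime divisor has codimension at most one in $S$, and in Case 2 also in $T$.
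\end{itemize}
This is possible because a divisorial valuation restricts to a trivial or divisorial valuation on a subfield, and only finitely many divisors of $W_0$ violate ($*$) on given models. Condition ($*$) persists under further blow-ups of $W$.

We keep the notation $H$ for the pull-back, which is semiample, and we write $\Delta$ for the strict transform. Equation (\ref{mmp}) still holds with $G$ effective and $\sigma$-exceptional. A bar denotes the closure of a divisor on the generic fiber over $S$.

Write $D_1\gtrsim D_2$ if $D_1-D_2$ is $\QQ$-linearly equivalent to a divisor whose coefficients at all non-negligible prime divisors are non-negative. Put $J=K_{W/S}+H$. We will show that
\begin{equation}\label{goal}
    J+\epsilon\gtrsim\tfrac1{14}\pi^*\Delta
\end{equation}
for $\QQ$-divisors $\epsilon$ with arbitrarily small numerical class. By Lemma \ref{disclem}, the divisor $K_S+\frac1{14}\Delta$ is at least the pull-back of the corresponding divisor on $S_0$. So the theorem follows by pushing (\ref{goal}) forward to $W_0$.

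\subsection{Case 1: the quadric}
Let $E_i$ be the $\sigma$-exceptional curves and let $\Xi=\sum\bar E_i$. After blowing up $W$, we may assume that $\Xi$ has simple normal crossings. We have
\begin{equation*}
    J\sim_{\QQ}\bar G+V,
\end{equation*}
where $V$ is vertical, that is, has no component dominating $S$. For divisible $m$ this identifies $\O(mH)$ with $\omega_{W/S}^{-m}(m\bar G+mV)$.

On $W_k$, write $K_{W_k}=\sigma^*K_Q+\sum a_iE_i$ and $H\sim_{\QQ}-\sigma^*K_Q-\sum h_iE_i$. Then $G=\sum(a_i-h_i)E_i$, so $h_i\leqslant a_i$. For divisible $m$, the free system $|mH|$ on $W_k$ gives a subsystem of $|-mK_Q|$ without fixed curves, whose base ideal has order $mh_i$ along $E_i$. Applying $h_i\leqslant a_i$ to the first blow-up over each geometric base point, we see that Lemma \ref{lctlem} applies. It gives $5h_i\leqslant4(a_i+1)$. Put $L=4K_{W/S}+5H+4\Xi$. Then
\begin{equation*}
    L|_{W_k}\sim_{\QQ}-\sigma^*K_Q+\sum\big(4(a_i+1)-5h_i\big)E_i ,
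\end{equation*}
and hence $H^0(W_k,mL)=H^0(Q,\omega_Q^{-m})$ for divisible $m$.

Represent $H$ by $\frac1m$ times a general member of $|mH|$. The pair $(W,\frac54H+\Xi)$ is then log canonical. For a log canonical pair $(W,\Theta)$ with $r(K_W+\Theta)$ Cartier, the sheaf $\pi_*\O(r(K_{W/S}+\Theta))$ is weakly positive \cite[Theorem 4.13]{Cam}, \cite[Theorem 1.1]{Fuj}. So $\pi_*\O(mL)$ is weakly positive for divisible $m$.

Fix an ample divisor $M$ on $S$ and a small rational number $\eta>0$. By the definition of weak positivity, for some divisible $m$ the sections of $m(L+\eta\pi^*M)$ that are defined over the complement of a codimension two subset of $S$ have no common zero on $Q$. Let $f_1,f_2$ be general sections of $mH$, and let $g$ be a general one of the sections just described. Regard all three as elements of $H^0(Q,\omega_Q^{-m})$. They have no common zero on $Q$. Since $L\sim_{\QQ}-K_{W/S}+5\bar G+4\Xi+5V$, condition ($*$) gives
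\begin{equation}\label{orders}
    \ord_Ef_j\geqslant-mV_E,\qquad\ord_Eg\geqslant-m(5V+\eta\pi^*M)_E
\end{equation}
for every non-negligible vertical $E$. Here the subscript denotes the coefficient of $E$.

The ring $\bigoplus_lH^0(Q,\omega_Q^{-lm})$ is Cohen--Macaulay. So it is a free module over $k[f_1,f_2,g]$, with a finite homogeneous basis $\{e_j\}$. The products $e_jf_1^{n_1}f_2^{n_2}g^{n_3}$ of degree $l$ form a basis $s=(s_1,\dots,s_N)$ of $H^0(Q,\omega_Q^{-lm})$. By symmetry, each exponent $n_i$ has average $\frac l3+O(1)$ over this basis. As $\frac13(1+1+5)=\frac73$, the inequalities (\ref{orders}) yield
\begin{equation*}
    \frac1{lmN}\sum_i\ord_Es_i\geqslant-\Big(\frac73V+\frac\eta3\pi^*M+\Psi_l\Big)_E .
\end{equation*}
Here $\Psi_l$ is a vertical $\QQ$-divisor, accounting for the $e_j$ and the error term, whose support lies in a fixed divisor and whose coefficients are $O(1/l)$. Now apply Proposition \ref{quadricform} to $\theta_s=d(s)/\prod s_i^2$. We find that
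\begin{equation*}
    \frac{\pi^*\dv d(s)}{2lmN}+\frac73V+\frac\eta3\pi^*M+\Psi_l-\frac16\pi^*\Delta
\end{equation*}
has non-negative coefficient at every non-negligible prime divisor. Since $\bar G\geqslant0$, this gives
\begin{equation*}
    \tfrac73J+\tfrac\eta3\pi^*M+\Psi_l\gtrsim\tfrac16\pi^*\Delta .
\end{equation*}
Taking $\eta$ small and then $l$ large proves (\ref{goal}) in Case 1.

\subsection{Case 2: the conic bundle}
We express $K_{W/T}+H$ in two ways by an effective divisor on $T$, and then take a convex combination. For a divisor $Z$ on $T$, let $Z^h$ be its restriction to $\P^1_k$, and let $Z^v$ be its part vertical over $S$. We use the notation $D$ and $\gamma$ introduced before Lemma \ref{dichotomy}.

\medskip
\noindent\textit{Step 1: the discriminant of the conic bundle.}
Let $C$ be the generic fiber of $\varphi$. It is a closed subscheme of $W_0\times\Spec\CC(T)$, and $H$ is ample on $W_0$. So for large divisible $m$ there are $s_1,\dots,s_N\in H^0(W,mH)$ that restrict to a basis of $H^0(C,mH)\cong H^0(C,\omega_C^{-m})$. Let $H_i$ be their divisors on $W$. Regard $\theta_s$ as a rational section of $\omega_{W/T}^{2mN}$. Then
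\begin{equation*}
    V_1=\frac{\dv\theta_s}{2mN}+\frac1{mN}\sum H_i\ \sim_{\QQ}\ K_{W/T}+H
\end{equation*}
has no component dominating $T$. Define a divisor $Z_1$ on $T$ whose coefficient at a prime divisor $\Gamma$ is the minimum of $(V_1)_E/(\varphi^*\Gamma)_E$ over all prime divisors $E$ with $\varphi(E)=\Gamma$. Put $V_2=V_1-\varphi^*Z_1$, so that
\begin{equation}\label{z1}
    J\sim_{\QQ}\varphi^*(K_{T/S}+Z_1)+V_2 .
\end{equation}
Over each $\Gamma$, the coefficients of $V_2$ are non-negative and at least one of them is zero. By Proposition \ref{conicform} for $\varphi$, the divisor $Z_1$ is effective, and its coefficient is at least $\frac14$ wherever $\gamma$ ramifies. In particular $Z_1^h\geqslant\frac14D$.

Compare (\ref{z1}) with (\ref{mmp}) on $W_k$. The divisor $V_2-G$ is supported in fibers of $W_k\to\P^1_k$ and is numerically trivial over $\P^1_k$. By Zariski's lemma it is a combination of whole fibers. Both $V_2$ and $G$ are effective on $W_k$ and omit a component of every fiber. Hence $V_2|_{W_k}=G$ and $\deg Z_1^h=2+e\geqslant2$.

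\medskip
\noindent\textit{Step 2: the canonical bundle formula.}
Represent $H$ by $\frac1m$ times a general member of $|mH|$, and put $\Theta=H-V_2$. The pair $(W,\Theta)$ is effective and klt over the generic point of $T$, and $K_W+\Theta\sim_{\QQ}\varphi^*(K_T+Z_1)$. The canonical bundle formula \cite{Kaw98}, \cite[Theorem 0.2]{Amb} states that
\begin{equation*}
    Z_1\sim_{\QQ}\sum_\Gamma(1-c_\Gamma)\Gamma+M_T .
\end{equation*}
Here $c_\Gamma$ is the log canonical threshold of $\varphi^*\Gamma$ with respect to $(W,\Theta)$ over the generic point of $\Gamma$, and $M_T$ is the push-forward of a nef $\QQ$-divisor from a birational model of $T$. We have $c_\Gamma\leqslant1$, because $V_2$ omits a component over $\Gamma$.

We claim that $c_\Gamma=1$ when $\Gamma$ is the closure of a $k$-rational point $z$ in the support of $Z_1^h$. The fiber $f_z\subset F$ is a smooth conic without $k$-points, and it is not contained in the support of $H_F$ since $H$ is general. The divisor $H_F|_{f_z}$ has degree $2$, and every closed point of $f_z$ has degree at least $2$. So its coefficients are at most $1$. By inversion of adjunction, $(F,H_F+f_z)$ is log canonical near $f_z$. By (\ref{mmp}) and $V_2|_{W_k}=G$, the crepant pull-back of this pair is $(W_k,\Theta+\varphi^*z)$. This proves the claim.

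Fix an ample divisor $M$ on $T$ and a rational number $\eta>0$. As $T$ is smooth, $M_T+\eta M$ is the push-forward of an ample $\QQ$-divisor. So it has an effective representative that contains no component of $Z_1$. We conclude that there is an effective $\QQ$-divisor $Z_2\sim_{\QQ}Z_1+\eta M$ such that \textit{the supports of $Z_1^h$ and $Z_2^h$ have no $k$-rational point in common}. Note that $\deg Z_2^h\geqslant2$.

\medskip
\noindent\textit{Step 3: descent to $S$.}
The effective divisors $\frac47(Z_1^h-\frac14D)$ and $\frac37Z_2^h$ both have degree at least $\frac67$. Scale them down to divisors $\Sigma_1$ and $\Sigma_2$ of degree exactly $\frac67$, and put $\Sigma=\frac76(\Sigma_1+\Sigma_2)$. Then $\Sigma$ has degree $2$. Its coefficient at a $k$-rational point is at most $1$, because only one of $\Sigma_1,\Sigma_2$ contributes. Its coefficient at any other closed point is at most $1$ for degree reasons. So Lemma \ref{lineform} applies to $\Sigma$. By construction,
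\begin{equation*}
    K_{T/S}+\tfrac47Z_1+\tfrac37Z_2\geqslant\tfrac17(K_{T/S}+\bar D)+\tfrac67(K_{T/S}+\bar\Sigma)+\tfrac47Z_1^v .
\end{equation*}
The right side is $\QQ$-linearly equivalent to the vertical divisor
\begin{equation*}
    U=\tfrac17\big(\tfrac12\dv\theta_D+\bar D\big)+\tfrac67\big(\tfrac1r\dv\theta_\Sigma+\bar\Sigma\big)+\tfrac47Z_1^v .
\end{equation*}
Let $\Gamma\subset T$ be a prime divisor that maps onto a prime divisor $P\subset S$, with multiplicity $b$ in $\psi^*P$. Equation (\ref{wdef}) for $\psi$ gives
\begin{equation*}
    U_\Gamma\geqslant b-1+\tfrac b{14}\,w(\theta_D)+\tfrac47(Z_1)_\Gamma\geqslant0 .
\end{equation*}
Suppose that $P\subset\Delta$. If $b\geqslant2$, then $U_\Gamma\geqslant\frac b2$. If $b=1$, then Lemma \ref{dichotomy} and Step 1 give $w(\theta_D)\geqslant1$ or $(Z_1)_\Gamma\geqslant\frac14$. In every case $U_\Gamma\geqslant\frac b{14}$. Together with (\ref{z1}) and ($*$), this shows
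\begin{equation*}
    J+\tfrac{3\eta}7\varphi^*M\sim_{\QQ}\varphi^*\big(K_{T/S}+\tfrac47Z_1+\tfrac37Z_2\big)+V_2\gtrsim\tfrac1{14}\pi^*\Delta .
\end{equation*}
Since $\eta$ is arbitrary, (\ref{goal}) holds in Case 2. This completes the proof of Theorem \ref{positivity}. \qed

\section{Birational classification}\label{classsec}

\subsection{Bases of any dimension}
\begin{theorem}\label{main1}
Let $p\colon\Q\to S$ be a quadric surface bundle without a rational section.

(1) If $14K_S+\Delta$ is pseudo-effective, then $\Q$ is not rational.

(2) If $14K_S+\Delta$ is big, then for every Fano fibration $\tau\colon X\to Y$ and every birational map $\chi\colon X\dashrightarrow\Q$, the map $p\circ\chi$ factors rationally through $\tau$. If $\tau$ is a Mori fiber space, then it is birational over $S$ either to $Q\to\Spec k$ or to the conic bundle $\Bl_BQ\to\P^1_k$ for a closed point $B\in Q$ of degree $2$.
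\end{theorem}
\begin{proof}
(1) Let $n=\dim S$. Suppose that $W$ resolves a birational map $\Q\dashrightarrow\P^{n+2}$, and let $\ell$ be the pull-back of a hyperplane. On the surface $W_k$, the divisor $\ell$ is nef and big. By Kawamata--Viehweg vanishing, $h^0(K_{W_k}+j\ell)$ is a non-zero quadratic polynomial in $j\geqslant1$, so it is positive for some $j\leqslant3$. Thus Theorem \ref{positivity} applies to $H=3\ell$, and it shows that $K_W+3\ell$ is pseudo-effective. But this divisor has degree $-n<0$ on the pull-back of a general line, a contradiction.

(2) Let $W$ be a common resolution, with morphisms $\rho\colon W\to X$ and $\pi\colon W\to S$. Choose an ample divisor $M$ on $Y$ such that $-K_X+\tau^*M$ is ample, and put $H=\rho^*(-K_X+\tau^*M)$. Since $X$ is canonical, $K_W+H$ is the sum of $\rho^*\tau^*M$ and an effective $\rho$-exceptional divisor. So Theorem \ref{positivity} applies.

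Let $R$ be a general complete intersection curve in a general fiber of $\tau$. It lies in the locus over which $\rho$ is an isomorphism, so $(K_W+H)\cdot R=0$. The curves $R$ form a covering family, and therefore $(14K_S+\Delta)\cdot\pi_*R\leqslant0$. A big divisor has positive degree on every curve through a general point of $S$, so $\pi$ contracts $R$. Two general points of a general fiber of $\tau$ lie on such a curve. Hence $p\circ\chi$ factors through $\tau$.

In particular $\tau$ has relative dimension $1$ or $2$. Assume that it is a Mori fiber space. In relative dimension $2$, we have $\CC(Y)=k$ because $k$ is algebraically closed in $\CC(\Q)$. The generic fiber of $\tau$ is then a smooth del Pezzo surface of Picard rank one over $k$. In relative dimension $1$, the field $\CC(Y)$ is the function field of a curve over $k$, and we take a relatively minimal model of the generic fiber of $\tau$ over that curve. In both cases Proposition \ref{models} gives the result.
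\end{proof}

\begin{cor}\label{torelli}
In the hypotheses of Theorem \ref{main1} (2), a quadric surface bundle $\Q'\to S'$ is birational to $\Q$ if and only if there is an isomorphism $\CC(S)\cong\CC(S')$ under which the even Clifford algebras of the generic fibers are isomorphic.
\end{cor}
\begin{proof}
The bundle $\Q'\to S'$ is a Fano fibration of relative dimension $2$. By Theorem \ref{main1} (2), a birational map $\Q'\dashrightarrow\Q$ identifies $\CC(S')$ with $k$ and makes the generic fibers birational over $k$. Both are then anisotropic, so they are isomorphic by Wadsworth's theorem. It remains to recall that two smooth quadric surfaces over $k$ are isomorphic if and only if their even Clifford algebras are isomorphic $k$-algebras \cite[Theorem 15.7]{KMRT}.
\end{proof}

\subsection{Quadric surface bundles over surfaces}
Let $S$ be a surface. The double cover of $S$ branched along $\Delta$ with function field $k(\sqrt\delta)$ has at most ordinary double points. Let $S^+$ be its minimal resolution, so that $K_{S^+}$ is the pull-back of $K_S+\frac12\Delta$. By \cite[Theorem 5.10]{Xie},
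\begin{equation}\label{xie}
    \A_{\Q}\cong\D(S^+,\alpha)
\end{equation}
for a class $\alpha\in\Br(S^+)$, and $\alpha=0$ if and only if $p$ has a rational section. At the generic point, $\alpha$ is the class of the even Clifford algebra of $Q$, which is a quaternion algebra over $k(\sqrt\delta)$.

\begin{theorem}\label{main2}
Let $S$ be a rational surface and assume that $14K_S+\Delta$ is big. Then the following are equivalent:
\begin{enumerate}
    \item[(a)] $\Q$ is rational;
    \item[(b)] $p$ has a rational section;
    \item[(c)] $\A_{\Q}\cong\D(Z)$ for a smooth projective variety $Z$;
    \item[(d)] some Hodge class in $H^4(\Q,\ZZ)$ has odd degree on the fibers of $p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{main1} (1) gives (a)$\Rightarrow$(b), and projection from a section gives the converse. The equivalence (\ref{xie}) gives (b)$\Rightarrow$(c). The divisor $K_S+\frac12\Delta$ is big, so $K_{S^+}$ is big. If (c) holds, then Lemma \ref{twisted} shows that $\alpha$ vanishes at the generic point. Hence $\alpha=0$, and (b) holds. Finally, (b)$\Leftrightarrow$(d) is observed in \cite{HPT}. It follows from Springer's theorem and the integral Hodge conjecture in degree $4$ for quadric bundles over surfaces \cite[Corollaire 8.2]{CTV}.
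\end{proof}

\begin{theorem}\label{main3}
Let $\Q$ and $\Q'$ be quadric surface bundles over $\P^2$. Assume that $\Q$ is irrational and that its discriminant has degree greater than $42$. Then $\Q$ and $\Q'$ are birational if and only if $\A_{\Q}\cong\A_{\Q'}$.
\end{theorem}
\begin{proof}
The bundle $\Q$ has no rational section, and $14K_{\P^2}+\Delta$ is ample. Let $(S^+,\alpha)$ and $(S'^+,\alpha')$ be the twisted surfaces of $\Q$ and $\Q'$. By Corollary \ref{torelli} or by Lemma \ref{twisted}, either condition in the statement gives a birational map $S'^+\dashrightarrow S^+$ that matches the Brauer classes generically. So $S'^+$ is of general type, and the discriminant of $\Q'$ has degree at least $8$. Both surfaces are then minimal of general type. Hence the map is an isomorphism, it matches $\alpha$ with $\alpha'$, and $\A_{\Q}\cong\A_{\Q'}$ by (\ref{xie}).

Conversely, suppose that we have such an isomorphism. If $\deg\Delta=2d\geqslant8$, then $H^0(S^+,K_{S^+})=H^0(\P^2,\O(d-3))$. So $\CC(\P^2)$ is the subfield of $\CC(S^+)$ generated by ratios of holomorphic $2$-forms, and likewise for $S'^+$. The isomorphism therefore identifies these subfields. It also identifies the even Clifford algebras, since quaternion algebras with the same Brauer class are isomorphic. By Corollary \ref{torelli}, the varieties $\Q$ and $\Q'$ are birational.
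\end{proof}

\section{Examples}\label{exsec}
We apply the results to smooth hypersurfaces $\Q\subset\P^n\times\P^3$ of bidegree $(d,2)$. They are quadric surface bundles over $\P^n$ with $\deg\Delta=4d$.

\begin{ex}\label{highdim}
Let $n\geqslant3$. By the Lefschetz theorem, $H^4(\Q,\ZZ)$ comes from $\P^n\times\P^3$. So every class has even degree on the fibers, and there is no rational section. By Theorem \ref{main1}, \textit{every} smooth hypersurface of bidegree $(d,2)$ with $2d\geqslant7(n+1)$ is irrational. If the inequality is strict, then none of them is birational to a Fano variety with canonical singularities.
\end{ex}

\begin{ex}
Let $n=2$ and $d\geqslant11$. In the family of smooth hypersurfaces, the very general member is not stably rational \cite{Sch}, and the rational members are dense \cite{Pau}. By Theorem \ref{main2}, the locus of rational members is exactly the union of the Hodge loci of the classes with odd degree on the fibers. By Theorem \ref{main3}, two members outside this locus are birational if and only if their residual categories are equivalent.
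\end{ex}

\begin{ex}\label{sharp}
There are rational cubic fourfolds containing a plane whose quadric surface bundle over $\P^2$ has no rational section \cite{ABBV}. For these $2K_{\P^2}+\Delta\sim0$, so $14$ cannot be replaced by $2$ in Theorem \ref{main1} (1). For $d=n\geqslant3$, the hypersurfaces of Example \ref{highdim} are Fano, and $cK_{\P^n}+\Delta$ is ample for $c<4n/(n+1)$. So no constant less than $4$ works in Theorem \ref{main1} (2).
\end{ex}

\appendix
\section{Twisted surfaces of general type}
We record the twisted version of a special case of Kawamata's theorem \cite{Kaw02}. The argument is the standard one.

\begin{lemma}\label{twisted}
Let $Y$ be a smooth projective surface with $K_Y$ big, and let $Z$ be a smooth projective variety. If $\Phi\colon\D(Z,\beta)\to\D(Y,\alpha)$ is an equivalence for some Brauer classes $\alpha,\beta$, then there is a birational map $f\colon Z\dashrightarrow Y$ with $f^*\alpha=\beta$ in $\Br(\CC(Z))$.
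\end{lemma}
\begin{proof}
For a closed point $z\in Z$, put $\mathcal F_z=\Phi(\O_z)$. Since $\Phi$ commutes with Serre functors, we have $\dim Z=2$ and $\mathcal F_z\otimes\omega_Y\cong\mathcal F_z$. Let $C$ be an integral curve in the support of $\mathcal F_z$. Pull back a cohomology sheaf whose support contains $C$ to the normalization of $C$, where the Brauer class vanishes, and divide by torsion. Comparing degrees gives $K_Y\cdot C=0$.

Since $K_Y$ is big, some point $y$ lies on no such curve. The objects $\mathcal F_z$ form a spanning class, so $y$ lies in the support of one of them, necessarily as an isolated point. This object is simple and has no negative self-extensions. It is therefore a shift of $\O_y$ \cite[Lemma 4.5]{Huy}.

By \cite{CS}, the functor $\Phi$ has a twisted Fourier--Mukai kernel. The proof of \cite[Corollary 6.14]{Huy} is \'etale local. It shows that, over a neighborhood $U$ of $z$, the kernel is a shift of an invertible twisted sheaf on the graph of a morphism $f\colon U\to Y$. The existence of this sheaf means that $f^*\alpha=\beta|_U$. Finally, $f$ is injective because $\Phi$ is fully faithful, so $f$ is birational.
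\end{proof}

\end{document}
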